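# Self-similar asymptotics of a Maxwell gas under arbitrary deformation, and a freezing transition in uniform shear flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of every finite-energy solution of the Boltzmann equation for Maxwell molecules with a linear deformation force. The deformation matrix, the dimension and the restitution coefficient are arbitrary, and true Maxwell molecules without angular cutoff are included. Earlier results required a small deformation. After rescaling, every solution other than a Dirac mass converges to one profile, whose tail we identify. There are three regimes, and all three occur in uniform shear flow. At large shear rate no self-similar solution of finite energy exists. Typical speeds then become exponentially smaller than the thermal speed, their scale carries a Bramson correction, and the attracting profile has infinite energy.

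## 1. Introduction

### 1.1 The equation

Let $d\ge2$, let $A$ be a real $d\times d$ matrix, and let $\mathbb S$ be the unit sphere with its normalized measure. We study probability measures $f_t$ on $\mathbb R^d$ solving
$$\partial_tf=\operatorname{div}_v(Av\,f)+Q(f,f),\tag{1.1}$$
$$\int\psi\,Q(f,f)=\iiint b\big(|\widehat{v-v_*}\cdot\sigma|\big)\Big[\psi\big(v-z((v-v_*)\cdot\sigma)\sigma\big)-\psi(v)\Big]d\sigma\,f(dv)f(dv_*).$$
Here $\hat k=k/|k|$, $\sigma\in\mathbb S$ and $z\in[\frac12,1]$. The restitution coefficient is $2z-1$, so collisions are elastic when $z=1$.

Uniform shear flow at rate $a$ is the case $Av=av_2e_1$. It is the basic example of the homoenergetic solutions of the inhomogeneous Boltzmann equation, introduced by Galkin and Truesdell in the 1950s (see [GS, TM]).

By Bobylev's identity, $\varphi_t(k)=\int e^{-ik\cdot v}f_t(dv)$ solves
$$\partial_t\varphi=Bk\cdot\nabla\varphi+\int b\,[\varphi(k_+)\varphi(k_-)-\varphi(k)],\tag{1.2}$$
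where
$$B=-A^T,\qquad k_-=z(k\cdot\sigma)\sigma,\qquad k_+=k-k_-.$$
Throughout, $s=|\hat k\cdot\sigma|$, and $\int b\,(\cdots)$ means $\int_{\mathbb S}b(s)(\cdots)\,d\sigma$.

We assume that $b\ge0$ is bounded away from zero on compact subsets of some interval $(0,s_0]$, and that one of the following holds.

* **Cutoff:** $\int b<\infty$. We then put $\nu=0$.
* **Non-cutoff:** $\int b\,s<\infty$ and $b(s)\asymp s^{-1-\nu}$ as $s\to0$, with $0<\nu<1$. True Maxwell molecules have $\nu=\frac12$.

A *solution* is a weakly continuous family $f_t$, with a locally bounded moment of some order greater than $\nu$, that satisfies (1.2) integrated along the characteristics of the drift. Each datum of finite energy has exactly one solution (Lemma 2.2).

### 1.2 Previous results

Bobylev, Cercignani and Gamba [BCG] developed a general theory of self-similar asymptotics for isotropic Maxwell models. It is governed by a spectral function $\mu(p)$ and its minimum point $p_0$. It covers data with $1-\varphi_0\sim|k|^p$ and $p<p_0$. For scalar models, the cases $p=p_0$ and $p>p_0$ were settled by Bogus, Buraczewski and Marynych [BBM] and by Buraczewski, Kolesko and Meiners [BKM].

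Under shear the problem has no scalar reduction, and the known results are perturbative.

* James, Nota and Velázquez [JNV] constructed self-similar solutions of (1.1) for small $A$.
* Bobylev, Nota and Velázquez [BNV] extended the method of [BCG] to prove uniqueness and attraction, for small $A$ and data with a moment of order greater than 2. Bobylev [Bo] made the smallness explicit.
* For small deformations, Duan and Liu [DL] proved smoothness in shear flow, and Kepka [Ke] removed the cutoff. Carrillo, Chan, Duan and Li [CCDL] treated nearly elastic collisions.

Two questions were left open. The first is the behaviour for large $A$ [Ke]. The second is whether the profile has all moments, which was open even for arbitrarily small $A$ [Bo]. From the moment equations for shear flow, Montanero, Santos and Garzó [MSG1] argued that a scaled stationary state either fails to exist or has only finitely many moments. Simulations indicate algebraic tails [MSG2].

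We answer both questions. Both alternatives of [MSG1] occur, depending on the shear rate.

### 1.3 Results

The linearization of (1.2) at $\varphi=1$ is
$$\mathcal Lu=Bk\cdot\nabla u+\int b\,[u(k_+)+u(k_-)-u(k)].$$
We show in Section 3 that for each $p>\nu$ its semigroup $T_t$ has an eigenfunction $H_p$ that is continuous, homogeneous of degree $p$, and positive on $\mathbb S$:
$$T_tH_p=e^{\lambda(p)t}H_p .$$
The *spectral function* $\mu(p)=\lambda(p)/p$ decreases strictly up to a point $p_0\in(\nu,\infty)$ and then increases strictly. Put
$$\alpha=\min(p_0,2),\qquad\beta=\mu(\alpha),\qquad R(t)=t^{-\kappa/\alpha}e^{\beta t},$$
where
$$\kappa=\begin{cases}0&\text{if }p_0>2\quad\text{(regular regime)},\\ 1/2&\text{if }p_0=2\quad\text{(critical regime)},\\ 3/2&\text{if }p_0<2\quad\text{(frozen regime)}.\end{cases}$$

**Theorem 1 (convergence).** For every $A$, $b$ and $z$ there is an even probability measure $F$, with $\hat F(k)\to0$ as $|k|\to\infty$, that has the following property. Let $f_0$ have finite energy and mean $\bar v$, and suppose it is not a Dirac mass. Then there is $c>0$ such that the law under $f_t$ of
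$$\frac{v-e^{-tA}\bar v}{c\,R(t)}$$
converges weakly to $F$ as $t\to\infty$. The dilations of $F$ by $e^{\beta t}$ form a solution of (1.1). In the non-cutoff case $F$ has a smooth density, and the convergence holds in $L^1$ and in every Sobolev space $W^{l,2}$.

**Theorem 2 (tails).** Let $\omega\in\mathbb S$ and $r\to\infty$. The constants $C\in(0,\infty)$ below do not depend on $\omega$.

1. Let $p_0>2$. If $z=1$ and $A+A^T$ is a multiple of the identity, then $F$ is Maxwellian. In every other case there is a unique $p_*\in(p_0,\infty)$ with $\mu(p_*)=\mu(2)$, and
$$F(\omega\cdot v>r)\sim C\,H_{p_*}(\omega)\,r^{-p_*}.$$
2. If $p_0=2$, then $\int_{|\omega\cdot v|\le r}(\omega\cdot v)^2F(dv)\sim C\,H_2(\omega)\log r$.
3. If $p_0<2$, then $F(\omega\cdot v>r)\sim C\,H_{p_0}(\omega)\,r^{-p_0}\log r$.

In all regimes the temperature is asymptotic to a positive multiple of $e^{2\mu(2)t}$; see (3.4). The two theorems and convergence of types therefore give the following.

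**Corollary.** A non-Dirac self-similar solution of finite energy exists if and only if $p_0>2$. It is then unique up to dilation and translation. If $p_0\le2$, every centred solution of finite positive energy, rescaled by its thermal speed, converges weakly to $\delta_0$.

**Theorem 3 (freezing in shear flow).** Let $Av=av_2e_1$ with $a\ge0$. Then $p_0(a)$ is continuous, $p_0(0)>2$, and $p_0(a)\to\nu$ as $a\to\infty$. For each fixed $p>\nu$,
$$\lambda(p)\asymp a^{p/(p+1)}\qquad(a\to\infty).$$
Thus all three regimes occur, and every sufficiently large shear rate is in the frozen regime.

For true Maxwell molecules at large $a$, the thermal speed grows at an exponential rate of order $a^{2/3}$. The speed of a typical particle grows at rate $\beta=O(a^{1/3+\varepsilon})$. So the classical exact solution for the pressure tensor is carried by a vanishing fraction of the gas.

We do not prove that $p_0(a)=2$ has only one root, and we do not discuss rates of convergence.

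### 1.4 Method and credit

We use the pointwise Lipschitz property of [BCG] and a branching representation in the tradition of Wild and McKean; compare [BL, BLM]. The construction of $H_p$ follows an idea from products of random matrices [GL]. Theorem 2(1) uses implicit renewal theory in the manner of Goldie [Go].

In the variable $-\log|k|$, equation (1.2) is of Fisher–KPP type. The exponents $3/2$ and $1/2$ are those of Bramson [Br] and Aïdékon–Shi [AS]. Related results for matrix branching random walks are in [GMX1, GMX2]. The idea of matching a diffusive Dirichlet problem with a travelling wave is taken from [NRR].

These results do not apply directly. Our unknown is complex-valued, the types form a continuum, and the branching rate can be infinite. We give a direct proof based on an almost conserved first moment.

Constants $c,C>0$ may change from line to line. Subtracting $e^{-tA}\bar v$, we assume that $\bar v=0$. We write $u_0=1-\varphi_0$, so that $|u_0|\le C|k|^2$, and $L=\|B\|$.

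## 2. Branching representation

Consider particles in $\mathbb R^d\setminus\{0\}$ that move by $\dot k=Bk$ and split into $k_+$ and $k_-$ at rate $b\,d\sigma$. To allow an infinite rate, we lift the motion to the similarity group $\mathbb R_+\times SO(d)$. A state $g$ represents the position $ge_1$.

Identify $\sigma$ with $-\sigma$. For $s=e_1\cdot\sigma\in(0,1)$, let $\Gamma_\pm(\sigma)$ be the similarity that maps $e_1$ to $(e_1)_\pm$ and rotates only in the plane of $e_1$ and $\sigma$. These maps are smooth in $\sigma$, and
$$\|\Gamma_+\|\le1,\qquad\Gamma_+=I+O(s),\qquad\|\Gamma_-\|\le s.$$
With $\omega=\hat k$, put
$$\Omega(k)=(\omega\cdot B\omega)I+(B\omega)\omega^T-\omega(B\omega)^T.$$
This is a scalar plus a skew matrix, and $\Omega(k)k=Bk$.

Each particle carries an independent Poisson process of marks $(t,\sigma)$ with intensity $dt\,b\,d\sigma$. At a mark, its state is multiplied on the right by $\Gamma_+(\sigma)$, and it has a child whose state receives the factor $\Gamma_-(\sigma)$ instead.

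Precisely, let $\Gamma_j(t)$ be the time-ordered product of these factors along the line of descent of particle $j$. It converges, because $\sum s<\infty$ almost surely along the line on bounded time intervals. Given an initial state $g$ with $ge_1=k$, define
$$\dot{\tilde g}=\Omega(\tilde g\,\Gamma_j(t)e_1)\,\tilde g,\qquad\tilde g(0)=g,\qquad K_j(t)=\tilde g(t)\Gamma_j(t)e_1 .$$

The *$m$-th truncated system* ignores the marks with $s<1/m$ and their offspring. It is the ordinary branching process with kernel $b1_{s\ge1/m}$. By continuous dependence for ODEs, each position $K_j(t)$ is the limit of its truncations and is continuous in $(g,B)$. Hence the law of the configuration depends on $g$ only through $k$, and it is equivariant under $k\mapsto rk$ for real $r\ne0$. Independence of the marks gives the branching property.

Let $\rho_j$ be the product of the values of $s$ at the births in the ancestry of $j$. Fix $q>\nu$, put $b_q=\int b\,s^q$, and let $Z_t=\sum_j\rho_j^q$, summed over the particles born by time $t$. In the truncated system,
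$$\tfrac d{dt}\mathbb EZ_t\le b_q\,\mathbb EZ_t,\qquad\tfrac d{dt}\mathbb EZ_t^2\le3b_q\,\mathbb EZ_t^2 .$$
Also $|K_j(t)|\le e^{Lt}\rho_j|k|$ and $|k_+|^2+|k_-|^2\le|k|^2$. By monotone convergence, the full system and all truncations satisfy
$$\mathbb E\Big(\sum_j|K_j(t)|^q\Big)^2\le e^{Ct}|k|^{2q},\qquad\sum_j|K_j(t)|^2\le e^{2Lt}|k|^2.\tag{2.1}$$

Call a complex Borel function $u$ *admissible* if $|1-u|\le1$ and $|u|\le C|k|^q$ for some $q>\nu$. Define
$$S_tu(k)=1-\mathbb E\prod_j\big(1-u(K_j(t))\big),\qquad T_tu(k)=\mathbb E\sum_ju(K_j(t)),\qquad\mathcal D=T_1-S_1 .$$
The definition of $T_t$ needs only the bound $|u|\le C|k|^q$. Both families are semigroups and commute with dilations. For continuous $u$ they are the limits of their truncations $S^m_t$ and $T_t^m$, by domination with $\rho_j^q$.

**Lemma 2.1.** Let $u,u',\bar u$ be admissible.

(a) $|S_tu-S_tu'|\le T_t|u-u'|$. On $[0,1]$-valued functions, $S_t$ preserves order and $S_t\le T_t$.

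(b) If $|u|\le C|k|^q$ with $q>\nu$, then $|T_tu-S_tu|\le C_t\min(|k|^q,|k|^{2q})$.

(c) If $0\le\bar u\le1$ and $|u|\le C_0\bar u$, then $|S_tu|\le CS_t\bar u$ and $|\mathcal Du|\le C\mathcal D\bar u$. The constant $C$ depends only on $C_0$.

*Proof.* Part (a) follows by telescoping products. For (b), use (2.1) and the identity
$$\sum_ju_j-1+\prod_j(1-u_j)=\sum_ju_j\Big(1-\prod_{i<j}(1-u_i)\Big).$$
For (c), use the same identity and, over any index set,
$$\Big|1-\prod(1-u_i)\Big|\le\min\Big(2,\,C_0\sum\bar u_i\Big)\le C\big(1-e^{-\sum\bar u_i}\big)\le C\Big(1-\prod(1-\bar u_i)\Big).\qquad\square$$

**Lemma 2.2.** Let $\varphi_0$ be a characteristic function such that $u_0=1-\varphi_0$ is admissible. Then $\varphi_t=1-S_tu_0$ is the unique solution of (1.2).

*Proof.* Conditioning on the first mark shows that $\varphi^m_t=1-S^m_tu_0$ is the unique bounded solution of the truncated equation. It is a characteristic function, by Wild's iteration.

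By (2.1), $|1-\varphi^m_t|\le C|k|^{q'}$ for some $q'>\nu$, uniformly in $m$ and locally uniformly in $t$. This bounds a moment of some order $q\in(\nu,1]$. Hence the $\varphi^m_t$ are uniformly $q$-Hölder, and the bracket in (1.2) is $O(s^q|k|^q)$. Dominated convergence and Lévy's continuity theorem give existence.

By the same Hölder bound, any solution $\varphi$ solves the truncated equation with an error at most $C\varepsilon_m|k|^q$, where $\varepsilon_m=\int b\,s^q1_{s<1/m}$. Iterating Duhamel's inequality for the difference gives
$$|\varphi_t-\varphi^m_t|\le C\varepsilon_m\int_0^tT^m_r|\cdot|^q\,dr\longrightarrow0.\qquad\square$$

From now on we write $k=e^{-x}\omega$ with $(x,\omega)\in\mathbb R\times\mathbb S$.

**Lemma 2.3.** There are $t_0,c>0$ and a bounded interval $\mathcal I$ such that, for all $u\ge0$,
$$T_{t_0}u(x,\omega)\ge c\int_{\mathcal I}\int_{\mathbb S}u(x+y,\omega')\,d\omega'\,dy .$$

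*Proof.* Take $|k|=1$ and a small time $\tau$. In $T_\tau u$ keep only the grandchildren of the initial particle. By the Mecke formula, their contribution is the integral, over two birth times and over $b\,d\sigma_1\,b\,d\sigma_2$, of
$$\mathbb E\,u\Big(\Phi_3\big(\Phi_2(\Phi_1(g)\Gamma_-(\sigma_1))\,\Gamma_-(\sigma_2)\big)e_1\Big).$$
Here the $\Phi_i$ are independent one-particle evolution maps over times at most $\tau$.

The sum of the values of $s$ over their marks has mean $\tau b_1$. By the defining ODE, for small $\tau$ the $\Phi_i$ are therefore as close as we like to the identity in $C^1$ on compact sets, with probability at least $\frac12$.

When the $\Phi_i$ are the identity, a smooth change of the variable $\sigma_2$ turns the argument of $u$ into
$$(\sigma_1,\sigma')\longmapsto z^2(e_1\cdot\sigma_1)(\sigma_1\cdot\sigma')\,g\sigma' .$$
Consider a point with $\sigma'=e_1$ and $e_1\cdot\sigma_1=s_0/2$. The map is a submersion there: $\sigma'$ controls the direction and $\sigma_1$ controls the length. Both factors $b$ are bounded below near this point.

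By the inverse function theorem, the image measure under any small $C^1$ perturbation dominates a fixed multiple of Lebesgue measure on a ball of fixed radius about $z^2s_0^2k/4$. This is uniform in $g\in SO(d)$. Thus $T_\tau$ dominates a kernel
$$c\,1_{\{x'-x\in\mathcal I_0\}}1_{\{|\omega'-\omega|<\delta\}}\,dx'\,d\omega'.$$
The sphere is connected, so a finite power of this kernel gives the claim. $\square$

Changing the unit of time, we assume $t_0=1$.

## 3. The spectral function

### 3.1 Eigenfunctions

Fix $p>\nu$. Let $T'_t$ be the semigroup with $B^T$ in place of $B$, and let $\Psi(k,v)=|k\cdot v|^p$. We claim that
$$T_t[\Psi(\cdot,v)](k)=T'_t[\Psi(k,\cdot)](v).\tag{3.1}$$

It suffices to treat truncated kernels. Then $T_t$ is a Dyson series in the flow and the operator $u\mapsto\int b\,[u(k_+)+u(k_-)]$. The flow $e^{tB}$ in $k$ acts on $\Psi$ as the flow $e^{tB^T}$ does in $v$. The collision operator also acts identically on $\Psi$ in either variable: apply to $\sigma$ the reflection that exchanges $\hat k$ and $\hat v$. Operators in different variables commute, so each word acting in $k$ equals the reversed word acting in $v$. Summing proves (3.1).

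By (3.1), $T_t$ preserves the cone of functions
$$k\mapsto\int_{\mathbb S}|k\cdot v|^p\,m(dv),$$
where $m$ is a finite positive measure. The elements with spherical mean 1 form a compact convex subset of $C(\mathbb S)$. Schauder's theorem gives such an element with $T_1H_p=e^{\lambda(p)}H_p$. It is even, and it is strictly positive on $\mathbb S$ by Lemma 2.3.

Define
$$P_tw=e^{-\lambda(p)t}H_p^{-1}\,T_t(H_pw),\qquad P=P_1 .$$
Then $P$ is a Markov kernel on $\mathbb R\times\mathbb S$ that commutes with translations in $x$. Denote its chain by $X_n=(x_n,\omega_n)$. By Lemma 2.3,
$$P=\varepsilon_0\mathsf Q+(1-\varepsilon_0)\mathsf R,\qquad0<\varepsilon_0<1.\tag{3.2}$$
Here $\mathsf R$ is Markov, and $\mathsf Q$ adds to $x$ a uniform variable on $\mathcal I$ and independently resamples $\omega$ uniformly.

By Doeblin's theorem, $\omega_n$ converges to a unique stationary law $\varpi\ge\varepsilon_0\,d\omega$, uniformly and exponentially fast in total variation. By uniqueness, $\varpi$ is even. The measure $\mathfrak m=dx\otimes\varpi$ is $P$-invariant.

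The function $P_t1$ is a bounded $P$-harmonic function of $\omega$, hence constant. This constant is multiplicative in $t$, locally bounded, and equal to 1 at $t=1$. So $T_tH_p=e^{\lambda(p)t}H_p$ for all $t$.

For $t\le1$, the displacement in $x$ under $P_t$ is at least $-L$. It has a uniformly bounded exponential moment, by (2.1) with $q\in(\nu,p)$.

### 3.2 Perturbation theory

Following Nagaev, consider on bounded Borel functions on $\mathbb S$ the operators
$$\widehat P_\theta\phi(\omega)=\mathbb E_{(0,\omega)}\big[e^{i\theta x_1}\phi(\omega_1)\big].$$
They are analytic in $\theta$ near 0. The operator $\widehat P_0$ has the simple eigenvalue 1, and the rest of its spectrum lies in a smaller disc. So the leading eigenvalue $e^{\Lambda(\theta)}$ and its projection $\Pi_\theta$ are analytic near 0 [Ka, Chapter VII].

For small real $\eta$, the function $H_{p+\eta}/H_p$ is a positive eigenfunction of $\widehat P_{i\eta}$. Hence $\Lambda(i\eta)=\lambda(p+\eta)-\lambda(p)$. It follows that $\lambda$ is analytic and
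$$\Lambda(\theta)=-i\lambda'(p)\theta-\tfrac12\lambda''(p)\theta^2+O(\theta^3),\qquad\mathbb E_\varpi x_1=-\lambda'(p).\tag{3.3}$$
Under $\mathbb E_\varpi$ the chain starts from $x_0=0$ and $\omega_0\sim\varpi$. By (3.2), $\|\widehat P_\theta\|\le1-c\theta^2$ for small real $\theta$. Therefore $\lambda''(p)>0$.

Take $p=2$. As $k\to0$, the ratio $u_0/H_2$ tends uniformly to
$$\phi_0(\omega)=\frac1{2H_2(\omega)}\int(\omega\cdot v)^2f_0(dv),$$
and $\varpi(\phi_0)>0$. By Lemma 2.1(b), $S_tu_0/H_2\to e^{\lambda(2)t}P_t\phi_0$ uniformly as $k\to0$. Thus
$$\int(\omega\cdot v)^2f_t(dv)=2e^{\lambda(2)t}H_2(\omega)\,P_t\phi_0(\omega),\qquad P_t\phi_0\to\varpi(\phi_0)\ \text{ uniformly as }t\to\infty.\tag{3.4}$$

### 3.3 The shape of $\mu$

Let $w\ge0$ be nonzero, $p$-homogeneous and $C^1$ away from 0. The truncations of $\mathcal Lw$ converge uniformly on $\mathbb S$, so $T_tw=w+\int_0^tT_r\mathcal Lw\,dr$. Comparing $w$ with $H_p$ gives
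$$\mathcal Lw\ge\ell w\ \Longrightarrow\ \lambda(p)\ge\ell;\qquad\mathcal Lw\le\ell w\ \text{ and }\ \min_{\mathbb S}w>0\ \Longrightarrow\ \lambda(p)\le\ell.\tag{3.5}$$
Put $\mu_\infty=\max_{\omega\in\mathbb S}\omega\cdot B\omega$.

**Lemma 3.1.** There is $p_0\in(\nu,\infty)$ such that $\mu$ decreases strictly on $(\nu,p_0]$ and increases strictly on $[p_0,\infty)$, with limit $\mu_\infty$. Moreover $\mu(2)<\mu_\infty$, unless $z=1$ and $A+A^T$ is scalar.

*Proof.* Taking $w=|k|^p$ in (3.5) gives
$$-pL\le\lambda(p)-\int b\,\big(|(e_1)_+|^p+|(e_1)_-|^p-1\big)\le p\mu_\infty .$$
So $\mu(p)\to\infty$ as $p\downarrow\nu$, and $\mu(p)<\mu_\infty$ for $p>2$.

Next let $e\in\mathbb S$ attain $\mu_\infty$. Take $w=(k\cdot e)^p$ with $p$ a large even integer, and let $|k|=1$. By convexity,
$$\int b\,[w(k_+)-w(k)]_-\le|k\cdot e|^{p-1}\int b\min(1,ps)=o(p)\,|k\cdot e|^{p-1}.$$
Given $\varepsilon>0$, it follows that $\mathcal Lw\ge p(\mu_\infty-\varepsilon)w$ on a fixed neighbourhood of $\pm e$, for large $p$.

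If $k\ne\pm e$, a suitable $\sigma$ nearly orthogonal to $k$ gives $|k_+\cdot e|>|k\cdot e|$. So, by compactness, outside that neighbourhood
$$\mathcal Lw\ge c\,(|k\cdot e|+c)^p-Cp\,|k\cdot e|^{p-1}\ge p\mu_\infty w$$
for large $p$. Hence $\limsup_{p\to\infty}\mu(p)=\mu_\infty$. Since $p^2\mu'=p\lambda'-\lambda$ is strictly increasing, the first assertion follows.

Finally, $H_2(k)=k^TNk$ with $N$ positive definite. Averaging $\mathcal LH_2=\lambda(2)H_2$ over $\mathbb S$ gives
$$\lambda(2)\operatorname{tr}N=\operatorname{tr}\big(N(B+B^T)\big)-2z(1-z)\,b_2\operatorname{tr}N.$$
This proves the second assertion. $\square$

### 3.4 Proof of Theorem 3

The number $e^{\lambda_{A'}(p)}$ lies between the minimum and the maximum of $T_1^{A'}H_p^A/H_p^A$. This ratio converges uniformly to $e^{\lambda_A(p)}$ as $A'\to A$. So $\lambda(p)$ is continuous in $A$. By strict unimodality of $\mu$, so is $p_0$.

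For $A=0$, put $y_\pm=|(e_1)_\pm|$. Then
$$\mu(3)-\mu(2)=\int b\,\Big[\tfrac13(y_+^3+y_-^3-1)-\tfrac12(y_+^2+y_-^2-1)\Big].$$
The bracket decreases in $y_+\in[1-y_-,1]$ and vanishes at $y_+=1-y_-$. Hence $\mu(3)\le\mu(2)$, and $p_0(0)>2$.

In shear flow, $Bk=-ak_1e_2$. Fix $p>\nu$. For small $\delta>0$, put
$$n(k)^2=k_1^2-\delta k_1k_2+\delta^2|k|^2\asymp k_1^2+\delta^2|k|^2,\qquad w=n^p,$$
and let $|k|=1$. We have $Bk\cdot\nabla n^2=a\delta(k_1^2-2\delta k_1k_2)$. Therefore
$$|Bk\cdot\nabla w|\le Ca\delta\,w\ \text{ everywhere},\qquad Bk\cdot\nabla w\ge ca\delta\,w\ \text{ if }|k_1|\ge4\delta .$$
Since $n$ is a norm, $|n(k_+)-n(k)|\le n(k_-)\le C(s/\delta)\,n(k)$. This gives
$$\int b\,[w(k_+)+w(k_-)-w(k)]\le C\delta^{-p}w,$$
$$\int b\,[w(k_+)-w(k)]\ge-w\int b\min(1,Cs/\delta)\ge-C\delta^{-\nu}w .$$
Also $\int b\,w(k_-)\ge c\int b\,|s\sigma_1|^p\ge c$. This is at least $c\delta^{-p}w$ when $|k_1|\le4\delta$.

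Choose $\delta$ so that $a\delta=\varepsilon\delta^{-p}$, with $\varepsilon$ small and fixed. Since $p>\nu$, the estimates show that $\mathcal Lw\asymp\delta^{-p}w$ for large $a$. By (3.5), $\lambda(p)\asymp a^{p/(p+1)}$.

If $\nu<p<p'$, then $\mu(p)<\mu(p')$ for large $a$, which forces $p_0<p'$. Thus $p_0(a)\to\nu$. $\square$

**The moving frame.** From now on we replace $B$ by $B-\beta I$, and $L$ denotes the norm of the new matrix. This divides velocities by $e^{\beta t}$, leaves $H_p$ and $p_0$ unchanged, and makes $\lambda(\alpha)=0$. Unless stated otherwise, $H=H_\alpha$ and $P$ is the chain with $p=\alpha$. We write $u_t=S_tu_0$.

## 4. Estimates for the chain

We use the norms
$$\|w\|_1=\int|w|\,d\mathfrak m,\qquad\|w\|_*=\sup_\omega\int|w(x,\omega)|\,dx .$$
The operator $P$ contracts both of them, as well as the supremum norm. The first two lemmas concern the chain at a general $p>\nu$.

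**Lemma 4.1.** For bounded $w$ and $n\ge1$,
$$|P^nw(x,\omega)-P^nw(x',\omega')|\le C(1+|x-x'|)\,n^{-1/2}\|w\|_\infty .$$

*Proof.* Expand $P^n$ using (3.2). A word with $j\geq1$ factors $\mathsf Q$ contains the $j$-fold convolution power in $x$ of a uniform density, and this convolution commutes with the other factors. That power is unimodal with maximum at most $Cj^{-1/2}$. So translation by $y$ changes it by at most $C|y|j^{-1/2}$ in $L^1$. Averaging over the binomial variable $j$ proves the case $\omega=\omega'$.

In general, write
$$P^n=\sum_{i<n}\varepsilon_0(1-\varepsilon_0)^i\,\mathsf R^i\mathsf QP^{n-1-i}+(1-\varepsilon_0)^n\mathsf R^n .$$
The function $\mathsf QP^{n-1-i}w$ depends only on $x$, and it obeys the estimate with $n-i$ in place of $n$. The mean absolute displacement under $\mathsf R^i$ is at most $Ci$. Now sum over $i$. $\square$

**Lemma 4.2.** Suppose $\lambda(p)=0<\lambda(q)$ with $q>p$. Let $Z_n\ge0$ be functions on $\{x\ge-L\}$ such that $Z_0\le C$, $Z_n\le C$ on $\{-L\le x\le0\}$, and
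$$Z_{n+1}\le PZ_n+Ce^{-(q-p)x}\quad\text{for }x>0 .$$
Then the $Z_n$ are uniformly bounded.

*Proof.* The function $\phi=H_q/H_p$ is bounded on $\{x\ge-L\}$, and $P\phi-\phi\ge ce^{-(q-p)x}$. Choose $C_2$ large, and then $C_1$ large. Induction gives $Z_n\le C_1-C_2\phi$. $\square$

For the rest of this section assume $p_0\le2$. Then $\lambda'(\alpha)=0$, so the chain is centred. Put $\gamma=\lambda''(\alpha)>0$.

The mean step $\bar m(\omega)=\mathbb E_{(0,\omega)}x_1$ has $\varpi$-mean zero. Hence $\ell_0=\sum_{n\ge0}P^n\bar m$ is bounded and even, and
$$\ell(x,\omega)=x+\ell_0(\omega)$$
satisfies $P\ell=\ell$. The function $P_t\ell-\ell$ is a bounded $P$-harmonic function of $\omega$, so it is a constant. This constant is additive in $t$, locally bounded, and zero at $t=1$. Thus $P_t\ell=\ell$ for all $t$.

**Lemma 4.3.** Let $K\ge0$, $\tau=\min\{i:x_i\le-K\}$ and $y=1+K+x_0^+$. For $j\ge1$,
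$$\mathbb P(\tau>j)\le Cy\,j^{-1/2},\qquad\mathbb E[x_j^+;\tau>j]\le Cy,\qquad\mathbb E[(x_j^+)^2;\tau>j]\le Cy^2j^{1/2}.$$

*Proof.* We may assume $x_0>-K$. Then
$$Y_i=\ell(X_{i\wedge\tau})+K+L+\|\ell_0\|_\infty$$
is a nonnegative martingale. This gives the second bound.

By (3.2), each increment $\xi$ before $\tau$ satisfies $|\xi|\ge c$ with conditional probability at least $c$. So the conditional mean of $e^{-\xi/r}$ is at least $1+c/r^2$ for $r\ge1$. Therefore
$$1\ge\mathbb Ee^{-Y_j/r}\ge e^{-Y_0/r}+\frac c{r^2}\sum_{i<j}\mathbb E[e^{-Y_i/r};\tau>i]\ge1-\frac{Y_0}r+\frac{cj}{r^2}\Big(\mathbb P(\tau>j)-\frac{Y_0}r\Big).$$
Taking $r=\sqrt j$ gives the first bound. The third follows from $\mathbb EY_j^2\le Y_0^2+C\sum_{i<j}\mathbb P(\tau>i)$. $\square$

For small real $\theta$ we have $\|\varpi\Pi_\theta-\varpi\|\le C|\theta|$ and $\|\widehat P_\theta^j\|\le1$. By (3.3),
$$|e^{j\Lambda(\theta)}-e^{-j\gamma\theta^2/2}|\le Cj|\theta|^3e^{-cj\theta^2}\le C|\theta|.$$
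These give the following estimate, which is trivial when $\theta$ is not small. For all $j\ge0$ and real $\theta$,
$$\big|\mathbb E_\varpi[e^{i\theta x_j}\phi(\omega_j)]-e^{-j\gamma\theta^2/2}\,\varpi(\phi)\big|\le C|\theta|\,\|\phi\|_\infty .\tag{4.1}$$

When $\|(1+|x|)w\|_*<\infty$, define
$$w^\theta(\omega)=\int\frac{\sin\theta x}\theta\,w(x,\omega)\,dx,\qquad J_\theta(w)=\varpi(w^\theta).$$
In particular, $J_0(w)=\int xw\,d\mathfrak m$.

**Lemma 4.4.** For all $j\ge0$, $\theta\in\mathbb R$ and $K\ge1$,
$$\big|J_\theta(P^jw)-\mathbb E_\varpi[\cos(\theta x_j)\,w^\theta(\omega_j)]\big|\le CK\|w\|_1+Ce^{-cK}\|w\|_* .$$

*Proof.* By continuity we may assume $\theta\ne0$. Translation invariance and the addition formula show that the left side equals
$$\big|\theta^{-1}\mathbb E_\varpi[\sin(\theta x_j)\,\phi(\omega_j)]\big|,\qquad\text{where }\phi=\int\cos(\theta x)\,w\,dx .$$
Note that $\varpi(|\phi|)\le\|w\|_1$ and $\|\phi\|_\infty\le\|w\|_*$.

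Let $i=\min(j,\lceil K\rceil)$. Replacing $x_j$ by $x_{j-i}$ costs at most $\mathbb E_\varpi[|x_j-x_{j-i}|\,|\phi(\omega_j)|]$. Split according to whether $|x_j-x_{j-i}|$ exceeds a large multiple of $K$. The exponential moments then bound this cost by $CK\|w\|_1+Ce^{-cK}\|w\|_*$.

If $i=j$, nothing remains. Otherwise, the Markov property and (4.1) at $\pm\theta$ bound the remaining term by
$$C\|P^i\phi\|_\infty\le C\|w\|_1+Ce^{-cK}\|w\|_*.\qquad\square$$

## 5. The profile and the regular regime

**Proposition 5.1.** There is an even, admissible, radially nondecreasing function $U$ with values in $[0,1]$ such that $S_tU=U$ for all $t$, and $U(k)\to1$ as $|k|\to\infty$. Moreover:

(a) If $p_0>2$, then $0\le H-U\le C|k|^q$ for some $q>2$ with $\lambda(q)<0$.

(b) If $p_0\le2$, then $U/H=x^++O(1)$ on $\mathbb R\times\mathbb S$.

*Proof.* In each case we find an even, admissible, radially nondecreasing $\bar U$ with values in $[0,1]$ such that $S_t\bar U\le\bar U$ for $t\le1$. Then $S_t\bar U$ decreases in $t$ to a function $U$, which is stationary by dominated convergence.

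(a) Take $\bar U=1-e^{-H}$. Jensen's inequality gives $S_t\bar U\le\bar U$. Fix $q\in(2,\min(4,p_0))$, so that $\lambda(q)<0$. We have $0\le H-\bar U\le CH_q$. By Lemma 2.1(b),
$$0\le H-S_{n+1}\bar U\le T_1(H-S_n\bar U)+CH_q .$$
Summing a geometric series proves (a).

(b) Choose $K$ so large that $\ell+K\ge1/\alpha$ for $x\ge-L$, and $H\cdot(\ell+K)\ge1$ for $-L\le x\le0$. Put
$$\bar U=1\ \text{ for }x\le0,\qquad\bar U=\min\big(1,H\cdot(\ell+K)\big)\ \text{ for }x>0 .$$
This function is radially nondecreasing, and $\bar U\le C|k|^q$ for every $q\in(\nu,\alpha)$.

Particles started in $\{x>0\}$ stay in $\{x\ge-L\}$ up to time 1. So for $x>0$ and $t\le1$,
$$S_t\bar U\le H\,P_t(\ell+K)=H\cdot(\ell+K).$$
Hence $S_t\bar U\le\bar U$.

Let $Z_n=\ell+K-S_n\bar U/H$, and fix $q\in(\max(\nu,\alpha/2),\alpha)$. Lemma 2.1(b) gives $Z_{n+1}\le PZ_n+Ce^{-(2q-\alpha)x}$. Since $\lambda(2q)>0$, Lemma 4.2 bounds $Z_n$ on $\{x\ge-L\}$. This proves (b) for $x\ge0$. For $x<0$, use $U/H\le Ce^{\alpha x}$.

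In both cases $U\ge c>0$ on a small sphere. By monotonicity, $l=\limsup_{|k|\to\infty}(1-U)<1$. Now $|K_j(1)|\ge e^{-L}\|\Gamma_j(1)\|\,|k|$, and with some probability $c>0$ there are at least two particles at time 1. Applying Fatou's lemma to $S_1U=U$ gives $l\le(1-c)l+cl^2$. So $l=0$. $\square$

Put $U_c(k)=U(c^{1/\alpha}k)$. We shall prove that for some $c>0$,
$$u_t(t^{\kappa/\alpha}k)\longrightarrow U_c(k)\qquad\text{for every }k.\tag{5.1}$$
Since $U$ is continuous at 0, Lévy's theorem then shows that $1-U$ is the characteristic function of a probability measure $F$. It also gives the weak convergence in Theorem 1. By Lemma 2.2, $F$ is a self-similar profile.

**Proof of (5.1) when $p_0>2$.** Take $c=\varpi(\phi_0)$ and fix $\varepsilon>0$. Choose $r$ with $\|P_r\phi_0-c\|_\infty<\varepsilon$. By the argument for (3.4) and Proposition 5.1(a),
$$|u_r-U_c|\le2\varepsilon H+C_\varepsilon H_q .$$
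Lemma 2.1(a) gives $|u_{r+t}-U_c|\le2\varepsilon H+C_\varepsilon e^{\lambda(q)t}H_q$. Let $t\to\infty$ and then $\varepsilon\to0$. $\square$

## 6. The critical and frozen regimes

Assume $\alpha=p_0\le2$. Put $V_n=u_n/H$ and $D_n=\mathcal Du_n/H$. Then
$$V_{n+1}=PV_n-D_n,\qquad|V_{n+1}|\le P|V_n| .\tag{6.1}$$
Since $V_0$ is bounded, $|u_n|\le\min(2,C|k|^\alpha)$. Apply Lemma 2.1(b) with $q=\alpha$ and with some $q\in(\nu,\alpha)$. This gives $\delta_0>0$ such that, uniformly in $n$,
$$|V_n|\le C\min(1,e^{\alpha x}),\qquad|D_n|\le Ce^{-\delta_0|x|}.\tag{6.2}$$

So the nonlinearity acts like an absorbing barrier near $x=0$. We study the solution on the diffusive scale, through
$$w_n(\xi,\omega)=n^{\kappa-1/2}\,V_n(\xi\sqrt n,\omega).$$

Suppose that the $w_n$ are uniformly bounded. Run the chain for $\lfloor n/2\rfloor$ steps, and stop it when $x\le-\frac2\alpha\log n$. By (6.1), (6.2) and Lemma 4.3,
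$$|V_n(x,\omega)|\le Cn^{-\kappa}(x^++\log n),\qquad n\ge2.\tag{6.3}$$

### 6.1 Matching

**Proposition 6.1.** Suppose the $w_n$ are uniformly bounded and converge locally uniformly on $(0,\infty)\times\mathbb S$ to a continuous function $w(\xi)$. Suppose also that $w(\xi)/\xi\to c>0$ as $\xi\downarrow0$. Then (5.1) holds with this $c$.

*Proof.* For large $t$, put
$$\Delta_r(k)=\frac{|u_r(t^{\kappa/\alpha}k)-U_c(k)|}{H(k)} .$$
By Lemma 2.1(a), $\Delta_{r+r'}\le P_{r'}\Delta_r$. Also $\Delta_r\le Ce^{\alpha x}$.

Fix a small $\varepsilon>0$, and set $j=\lfloor\varepsilon t\rfloor$ and $n=\lfloor t\rfloor-j$. By Proposition 5.1(b),
$$\Delta_n(x,\omega)=\big|t^\kappa V_n(x-\tfrac\kappa\alpha\log t,\omega)-cx^+\big|+O(1).$$
By (6.3), $\Delta_n\le C(x^++\log t)$ everywhere. For $\varepsilon\sqrt t\le x\le\varepsilon^{1/4}\sqrt t$ and large $t$, the hypothesis gives $\Delta_n\le\eta(\varepsilon)x$, where $\eta(\varepsilon)\to0$ as $\varepsilon\to0$. Hence for large $t$ and all $x$,
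$$\Delta_n\le C\varepsilon\sqrt t+\eta(\varepsilon)\,x^++C\varepsilon^{-1/4}t^{-1/2}(x^+)^2 .$$

Run the chain for $j$ steps, and stop it when $x\le-K$. Lemma 4.3 gives
$$\Delta_{\lfloor t\rfloor}(x,\omega)\le Ce^{-\alpha K}+C(1+K+x^+)^2\big(\varepsilon^{1/2}+\eta(\varepsilon)+\varepsilon^{1/4}\big).$$
Applying $P_{t-\lfloor t\rfloor}$ gives the same bound for $\Delta_t$, with a larger $C$. Let $t\to\infty$, then $\varepsilon\to0$, and then $K\to\infty$. $\square$

### 6.2 The critical regime

Here $\alpha=2$ and $\kappa=\frac12$. The $w_n$ are bounded by (6.2), so (6.3) holds. Recall that $V_0(x,\cdot)\to\phi_0$ uniformly as $x\to\infty$.

Start the chain at $x_0=\xi_n\sqrt n$, where $\xi_n\to\xi>0$, with arbitrary initial directions. Let $\tau=\min\{i:x_i\le n^{1/8}\}$ and $n'=n-\lfloor\sqrt n\rfloor$. By (6.1), (6.2) and optional stopping,
$$V_n(X_0)=\mathbb E[V_0(X_n);\tau>n]+\mathbb E[V_{n-\tau}(X_\tau);\tau\le n]+o(1).$$
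On $\{\tau\le n'\}$, (6.3) gives $|V_{n-\tau}(X_\tau)|\le Cn^{-1/8}$.

The martingale $\ell(X_i)$ has increments with uniformly bounded third moments. Its averaged conditional variances converge in probability, by uniform ergodicity of $\omega_i$. The martingale invariance principle [HH, Chapter 4] therefore gives a Brownian scaling limit, whose variance is $\gamma$ by (4.1). So $\mathbb P(\tau>n)$ and $\mathbb P(\tau>n')$ both tend to $\operatorname{erf}(\xi/\sqrt{2\gamma})$.

Using the mixing of $\omega_i$ between times $n'$ and $n$, we obtain
$$V_n(X_0)=\mathbb E[\phi_0(\omega_n);\tau>n']+o(1)\longrightarrow\varpi(\phi_0)\operatorname{erf}\big(\xi/\sqrt{2\gamma}\big).$$
Proposition 6.1 now proves (5.1). $\square$

### 6.3 The frozen regime

Here $\alpha<2$ and $w_n=nV_n(\xi\sqrt n,\omega)$. We verify the hypotheses of Proposition 6.1 in four steps.

**Step 1. Decay for real data.** In this step, $u_0$ is any $[0,1]$-valued function such that
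$$\|V_0\|_\infty+\|V_0\|_*\le C_0,\qquad\|xV_0\|_*\le C_0h,\qquad h\ge2 .$$
Constants may depend on $C_0$ but not on $h$.

We have $V_n\ge0$ and $D_n\ge0$. Put $m_n=\|V_n\|_1$ and $N_n=\|V_n\|_\infty$. Both sequences are nonincreasing, and $\|D_n\|_1=m_n-m_{n+1}$.

Apply Lemma 4.4 with $K$ a large multiple of $\log(n+2)$. Use (6.2) to bound the part of $\int|x|D_n\,d\mathfrak m$ where $|x|>K$. For all $j$ and $\theta$ this gives
$$|J_\theta(P^jD_n)|\le r_n:=C\big[(m_n-m_{n+1})\log(n+2)+(n+2)^{-2}\big].\tag{6.4}$$
Since $V_n=P^nV_0-\sum_{i<n}P^{n-1-i}D_i$, Lemma 4.4 also gives
$$|J_0(V_n)-J_0(V_0)|\le C+\sum_{i<n}r_i .\tag{6.5}$$
By (6.2),
$$\int x^-V_n\,d\mathfrak m\le Cm_n\log(n+2)+C(n+2)^{-2}.\tag{6.6}$$
The differences $m_i-m_{i+1}$ have bounded sum. Therefore
$$\|xV_n\|_1\le Ch_n,\qquad\text{where }h_n=h+\log(n+2).$$

We claim that such a bound, for any nondecreasing sequence $h_n\ge1$, implies
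$$N_n\le Ch_n/n,\qquad m_n\le Ch_n/\sqrt n .\tag{6.7}$$
For $\varepsilon>0$, splitting at $|x|=\varepsilon^2\sqrt n$ gives
$$m_n\le2\varepsilon^2\sqrt n\,N_n+\frac{Ch_n}{\varepsilon^2\sqrt n}.$$
Next, $V_{2n}\le P^nV_n$. Average Lemma 4.1 with respect to $\mathfrak m$ over a strip of width $\varepsilon\sqrt n$. This gives
$$N_{2n}\le\frac{m_n}{\varepsilon\sqrt n}+C(\varepsilon+n^{-1/2})N_n .$$
For a small fixed $\varepsilon$ and all large $n$, we obtain $N_{2n}\le\frac14N_n+Ch_n/n$. Induction and monotonicity prove (6.7).

Thus $m_n\le C\min(1,(h+\log(n+2))/\sqrt n)$. Summation by parts, splitting at $n=h^2$, gives
$$\sum_nr_n\le C+C\sum_n\frac{m_n}{n+1}\le C\log h .\tag{6.8}$$
Now (6.5) and (6.6) give $\|xV_n\|_1\le Ch$. So (6.7) holds with $h_n=h$.

**Step 2. The weak limit.** Return to $u_0=1-\varphi_0$. We have $|u_0|\le C\bar u_0$, where $\bar u_0=\min(1,|k|^2)$. Since $\alpha<2$, Step 1 applies to $\bar u_0$. Denote the corresponding quantities by $\bar V_n$ and $\bar D_n$. By Lemma 2.1(c),
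$$|V_n|\le C\bar V_n,\qquad|D_n|\le C\bar D_n .$$
Hence the $w_n$ are bounded, both uniformly and in $L^1(d\xi\otimes\varpi)$. Moreover, (6.4) holds for $D_n$ with a summable sequence $r_n$.

Fix $\vartheta\in\mathbb R$ and an integer $n_1$. Apply $J_{\vartheta/\sqrt n}$ to
$$V_n=P^{n-n_1}V_{n_1}-\sum_{n_1\le i<n}P^{n-1-i}D_i .$$
For the first term, use Lemma 4.4 with $K=C\log n_1$, and then (4.1). We obtain
$$\limsup_{n\to\infty}\big|J_{\vartheta/\sqrt n}(V_n)-e^{-\gamma\vartheta^2/2}J_0(V_{n_1})\big|\le\frac{C\log n_1}{\sqrt{n_1}}+\sum_{i\ge n_1}r_i .$$
The right side tends to 0 as $n_1\to\infty$. Taking $\vartheta=0$ shows that
$$M=\lim_{n\to\infty}J_0(V_n)$$
exists. The same argument applies to the data of Step 1. For general $\vartheta$ we get
$$\iint\sin(\vartheta\xi)\,w_n\,d\xi\,d\varpi\longrightarrow M\vartheta e^{-\gamma\vartheta^2/2}=\int_0^\infty\sin(\vartheta\xi)\,w(\xi)\,d\xi,$$
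where
$$w(\xi)=M\sqrt{2/\pi}\;\gamma^{-3/2}\,\xi\,e^{-\xi^2/(2\gamma)} .$$

Let $\psi\in C_c^\infty(0,\infty)$. Its odd extension is an integrable superposition of sines. By (6.2), $w_n\to0$ locally uniformly on $\{\xi<0\}$. So dominated convergence gives
$$\iint\psi\,w_n\,d\xi\,d\varpi\to\int\psi\,w\,d\xi .$$

**Step 3. Locally uniform convergence.** Fix $\delta>0$ and $\varepsilon\in(0,\frac12)$, and let $j=\lfloor\varepsilon n\rfloor$. Start the chain at $x_0\ge\delta\sqrt n$, and let $\tau=\min\{i:x_i\le\delta\sqrt n/2\}$. By (6.1),
$$|V_n-P^jV_{n-j}|(X_0)\le C\,\mathbb E\sum_{i<j}\bar D_{n-1-i}(X_i).$$

By (6.2), the terms with $i<\tau$ contribute $o(1/n)$. By the strong Markov property and (6.1) for $\bar V$, the remaining terms have expectation
$$\mathbb E\big[(P^{j-\tau}\bar V_{n-j}-\bar V_{n-\tau})(X_\tau);\ \tau<j\big]\le\frac Cn\,\mathbb P(\tau<j).$$
Doob's inequality for $\ell(X_i)$ gives $\mathbb P(\tau<j)\le C\varepsilon/\delta^2$ for large $n$.

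Now apply Lemma 4.1 to $P^jV_{n-j}$. Uniformly for $\xi,\xi'\ge\delta$,
$$|w_n(\xi,\omega)-w_n(\xi',\omega')|\le C\varepsilon\delta^{-2}+C\varepsilon^{-1/2}|\xi-\xi'|+o(1).$$
So the $w_n$ are asymptotically equicontinuous in $\xi$ and asymptotically independent of $\omega$. With Step 2, this gives $w_n\to w$ locally uniformly on $(0,\infty)\times\mathbb S$.

**Step 4. Positivity of $M$.** We have $V_n(x,-\omega)=\overline{V_n(x,\omega)}$, and $\varpi$ is even. So $M$ is real. By (6.6) and (6.7),
$$M=\lim_{n\to\infty}\int x^+\operatorname{Re}V_n\,d\mathfrak m .$$
On the data of Step 1, $M$ is therefore monotone in $u_0$. Replacing $u_0(k)$ by $u_0(e^hk)$ replaces $V_n$ by $e^{\alpha h}V_n(x-h,\omega)$. Since $m_n\to0$, this multiplies $M$ by $e^{\alpha h}$.

As $f_0$ is not a Dirac mass, there is a nonzero $\chi\in C_c(\mathbb R\times\mathbb S)$ with $0\le H\chi\le1-|\varphi_0|$. The product formula gives
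$$\operatorname{Re}u_n\ge1-|1-u_n|\ge S_n(H\chi).$$
So it suffices to prove $M>0$ for the datum $V_0=\chi$. By dilation and monotonicity, it suffices to prove it for $V_0=\chi(x-h,\omega)$ with one large $h$.

These data satisfy the assumptions of Step 1 with $C_0$ independent of $h$. By (6.5) and (6.8),
$$M\ge h\|\chi\|_1-C\log h .$$
Here $\|\chi\|_1>0$, because $\varpi\ge\varepsilon_0\,d\omega$. The right side is positive for large $h$.

Proposition 6.1 applies. This completes the proof of (5.1) in all three regimes. $\square$

## 7. Strong convergence without cutoff

Let $\nu>0$. Convergence of characteristic functions is locally uniform, and $U>0$ away from 0. So there is $\delta>0$ such that, for all large $t$,
$$|1-u_{t-r}(t^{\kappa/\alpha}k)|\le1-\delta\qquad(1\le|k|\le2,\ 0\le r\le1).$$

Start the branching process at a large $k$. Up to time 1, follow the line of descent that keeps the longer of $k_+$ and $k_-$ at each mark. Let $\mathcal N$ count the discarded vectors whose length lies in $[1,2]$. Conditionally on this line, the discarded subtrees are independent. Hence
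$$|1-u_t(t^{\kappa/\alpha}k)|\le\mathbb E(1-\delta)^{\mathcal N}.$$

Up to time 1, the logarithm of the followed length is at least $\log|k|-L$ minus a subordinator whose jumps are at most $\log2$. This subordinator has all exponential moments. So the length falls below $|k|^{1/2}$ with probability $O(|k|^{-l})$ for every $l$.

While the length is $\rho\ge|k|^{1/2}$, the count $\mathcal N$ increases at rate at least
$$\int b\,1_{\{1\le zs\rho\le2\}}\ge c|k|^{\nu/2}.$$
The exponential martingale of this counting process then gives
$$|1-u_t(t^{\kappa/\alpha}k)|\le C_l|k|^{-l}+e^{-c|k|^{\nu/2}},$$
uniformly for large $t$.

Dominated convergence yields convergence in every $W^{l,2}$, and uniform convergence of the densities. Scheffé's lemma gives convergence in $L^1$. This completes the proof of Theorem 1. $\square$

## 8. Proof of Theorem 2

### Parts 2 and 3

By Proposition 5.1(b),
$$1-\hat F(\rho\omega)\sim H(\omega)\,\rho^\alpha\log(1/\rho)\qquad(\rho\downarrow0).$$
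We use Pitman's Tauberian theorem [BGT, §8.1]. Let $Y$ be symmetric, and suppose $1-\mathbb E\cos\rho Y\sim\rho^\alpha l(1/\rho)$ with $l$ slowly varying. If $0<\alpha<2$, then
$$\mathbb P(|Y|>r)\sim\tfrac2\pi\Gamma(\alpha)\sin(\pi\alpha/2)\,r^{-\alpha}l(r).$$
If $\alpha=2$, then $\mathbb E[Y^2;|Y|\le r]\sim2l(r)$. Apply this to $Y=\omega\cdot v$.

### Part 1

If $z=1$ and $A+A^T$ is scalar, Maxwellians are self-similar solutions. So $F$ is Maxwellian by Theorem 1.

Otherwise Lemma 3.1 gives $p_*$. In the moving frame, $\lambda<0$ on $(2,p_*)$, $\lambda(p_*)=0$, and $\lambda'(p_*)>0$.

The nonnegative martingale $\sum_jH(K_j(n))$ has a limit $W(k)$, with $\mathbb EW(k)\le H(k)$. By the construction in Proposition 5.1(a),
$$1-U(k)=\mathbb Ee^{-W(k)} .$$
Also $W(\rho k)$ has the law of $\rho^2W(k)$. Under $F$, the variable $\omega\cdot v$ therefore has the law of $\sqrt{2W(\omega)}\,\mathcal G$, where $\mathcal G$ is an independent standard Gaussian.

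Comparing Laplace transforms in $S_1U=U$ shows that $W(k)$ has the law of $\Sigma=\sum_jW_j$. Here, given the positions at time 1, the $W_j$ are independent and have the laws of $W(K_j(1))$.

Put $G(k)=\mathbb E(W(k)-1)^+$. Since $(y-1)^+\le y-1+e^{-y}$, we have $G\le H-U\le C|k|^q$, with $q$ as in Proposition 5.1(a). So $T_nG\to0$, and
$$G=\sum_{n\ge0}T_n\mathcal E,\qquad\mathcal E=G-T_1G=\mathbb E\Big[(\Sigma-1)^+-\sum_j(W_j-1)^+\Big]\ge0 .\tag{8.1}$$

**A bound on $\mathcal E$.** Let $r>1$ and $\Sigma_j=\Sigma-W_j$. The bracket in (8.1) is at most
$$(\Sigma-\max_jW_j)1_{\Sigma>1}\le\Sigma^{r-2}\sum_jW_j\Sigma_j\le C\sum_j\big(W_j\Sigma_j^{r-1}+1_{r>2}\,W_j^{r-1}\Sigma_j\big).$$
Given the positions, $W_j$ and $\Sigma_j$ are independent. Minkowski's inequality and the second bound in (2.1) give
$$\sup_\omega\mathbb EW(\omega)^{\max(1,r-1)}<\infty\quad\Longrightarrow\quad\mathcal E\le C|k|^{2r}.\tag{8.2}$$
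If also $2r<p_*$, then (8.1) gives $G\le C|k|^{2r}$. Since
$$\mathbb E(W(\omega)-y)^+=y\,G(y^{-1/2}\omega),\tag{8.3}$$
all moments of $W(\omega)$ of order less than $r$ are then bounded uniformly in $\omega$.

Start from the first moment and iterate. This bounds all moments of order less than $p_*/2$. One more application of (8.2) gives $\mathcal E\le C|k|^{p_*+1}$.

**Renewal.** Now let $P$ be the chain at $p=p_*$. Put $\Theta=G/H_{p_*}$ and $\zeta=\mathcal E/H_{p_*}$. Then
$$\Theta=\sum_{n\ge0}P^n\zeta,\qquad0\le\zeta\le Ce^{-x},\qquad\zeta\le\Theta\le Ce^{(p_*-2)x}.$$
Lemma 4.2, applied to the partial sums, shows that $\Theta$ is bounded.

For fixed $n$ we have $|\Theta-P^n\Theta|\le C_ne^{-x}$. By Lemma 4.1,
$$\Theta(x+y,\omega')-\Theta(x,\omega)\to0\qquad(x\to\infty),$$
uniformly in $\omega$, $\omega'$ and bounded $y$.

Integrate $\zeta=\Theta-P\Theta$ over $\{x<x_*\}$. By stationarity of $\varpi$ and (3.3), as $x_*\to\infty$,
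$$\int_{x<x_*}\zeta\,d\mathfrak m=\mathbb E_\varpi\int_{x_*+x_1}^{x_*}\Theta(y,\omega_1)\,dy=\lambda'(p_*)\,\Theta(x_*,\omega)+o(1).$$
Thus $\Theta\to C_*=\|\zeta\|_1/\lambda'(p_*)$ as $x\to\infty$.

If $C_*$ were zero, then $\|\Theta\|_1\le\sum_n\|P^n\zeta\|_1=0$. This is impossible, because $G(k)\ge|k|^2U(\hat k)-1>0$ for large $|k|$. So $C_*>0$.

By (8.3) and the monotone density theorem [BGT, §1.7],
$$\mathbb P(W(\omega)>y)\sim C_*\big(\tfrac{p_*}2-1\big)H_{p_*}(\omega)\,y^{-p_*/2}.$$
Conditioning on $\mathcal G$ and using dominated convergence gives $F(\omega\cdot v>r)\sim CH_{p_*}(\omega)\,r^{-p_*}$. $\square$
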